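# Which Causal Effects Are Doubly Robust? A Characterization, with Consequences for Stochastic Interventions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A doubly robust estimator remains consistent when either of two nuisance functions is correct. Whether one exists depends on how the nuisance functions are chosen, and to our knowledge existing impossibility results concern one choice at a time. We settle the existence question over all variation independent choices, for estimands that average a function of a conditional distribution. For smooth, finite-dimensional families of conditional laws, a doubly robust estimator exists locally if and only if that function is a generalized eigenvalue of a matrix of conditional means, with left and right eigenvectors determined by separate nuisances. In particular, the function must be algebraic. We then list all analytic interventions on a propensity score whose effects are doubly robust. Incremental propensity score interventions are on the list, although they are widely regarded as only singly robust. The power tilt is on it exactly when its exponent is 1, 2 or 3. For the remaining interventions, the squared propensity error in the usual remainder can be replaced by its fourth power away from isolated propensity values, and no higher power is possible. A longitudinal Bernstein–von Mises theorem for the one-step posterior follows under these weaker rate conditions. Finally, we find all link functions that admit doubly robust estimation in a partially linear model. The probit link is not among them.

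## 1 Introduction

Causal analyses of observational data rest on models that may be wrong. An analyst estimating the effect of a drug can model who receives it, or how outcomes depend on patient characteristics, and can rarely be sure of either. Doubly robust estimators use both models and need only one to be correct (Robins et al., 1994; Scharfstein et al., 1999; Bang and Robins, 2005). Their bias is typically a product of two errors. This product is what allows flexible learners, and flexible priors, to support root-$n$ inference (Chernozhukov et al., 2018; Yiu et al., 2025).

Many effects of current interest appear to lack this protection. Stochastic interventions that modify the propensity score are a leading case. Kennedy (2019) and Kallus and Uehara (2024) require a consistent propensity estimate for incremental interventions. Schmidt and Wikle (2026) prove a Bernstein–von Mises (BvM) theorem for a broad class of such interventions under the condition
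$$\sqrt n\,\rho_n(\rho_n+\varepsilon_n)\to0, \tag{1}$$
where $\rho_n$ and $\varepsilon_n$ are the contraction rates for the propensity score and the outcome regression. They trace the term $\rho_n^2$ to the dependence of the intervention on the propensity score. Because of this term, no outcome model can compensate for a propensity rate slower than $n^{-1/4}$.

In this paper, we ask when such a term belongs to the estimand and when it is a product of the chosen nuisance functions. The distinction has mattered before. Robins and Rotnitzky (2001) raised the general question of when doubly robust estimators exist, and gave a negative answer for the partially linear logistic model with its usual nuisances. Chen (2007) and Tchetgen Tchetgen et al. (2010) then obtained doubly robust estimators in that model by changing the nuisances.

Several general results are available. Robins et al. (2008) introduced a class of functionals whose influence functions are bilinear in two nuisances. Rotnitzky et al. (2021) characterized the functionals whose bias has a prescribed product form, which they call mixed bias. Chernozhukov et al. (2022) relate double robustness to moments that are affine in the nuisances. Ying (2024) shows the role of convexity and gives existence conditions for a given parameterization. Wen et al. (2023) identify propensity-dependent interventions that are doubly robust with the usual nuisances. These results either start from a parameterization or assume the form of the bias. They do not say which estimands are doubly robust under *some* parameterization, or how to prove that none works.

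We answer both questions. The answer is rigid: a doubly robust estimand is algebraic, and its influence function is a Rayleigh quotient (Theorem 3.3). When one nuisance is a regression, double robustness forces mixed bias. When both nuisances are scalar, there is exactly one further family (Theorem 3.4). An intervention that replaces the propensity score $\pi$ by an analytic function $\Gamma(\pi)$ has a doubly robust effect if and only if
$$\Gamma(\pi)=\pi+\pi(1-\pi)\,\frac{N(\pi)}{Q(\pi)},\qquad \deg N\le1,\quad \deg Q\le2, \tag{2}$$
for polynomials $N$ and $Q$ (Theorem 4.1). The negative results apply to all estimators, not only to estimating equations.

Section 2 gives definitions, and Section 3 contains the general theory. Section 4 treats stochastic interventions and their one-step posteriors. Section 5 treats link functions, and Section 6 discusses limitations. Proofs are in the Supplementary Material, which follows the references.

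## 2 Stochastic Interventions and Double Robustness

### 2.1 Notation and Preliminaries

We observe $n$ independent copies of $Z=(X,O)$, where $X$ is a covariate. For a law $p$ of $O$ and a statistic $S$, write $p[S]=\int S\,dp$. Let $p(x)$ be the conditional law of $O$ given $X=x$, and suppose that it lies in a class $\mathcal C$. We always assume that if $p,q\in\mathcal C$, then $(1-\lambda)p+\lambda q\in\mathcal C$ for all small $\lambda>0$. Convex classes and relatively open classes both have this property.

The estimand is
$$\psi_P=E_P\,F\{p(X)\}$$
for a known function $F:\mathcal C\to\mathbb R$. When $F$ is differentiable, define
$$\ell_q(p)=F(q)+DF(q)(p-q),\qquad R(p,q)=F(p)-\ell_q(p).$$
Here $\ell_q(p)$ is the mean under $p$ of the uncentered efficient influence function computed at $q$. Thus $E\,R\{p(X),q(X)\}$ is the second-order remainder of the one-step estimator.

### 2.2 Stochastic Intervention Effects

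Let $O=(A,Y)$, with a binary treatment $A$ and an integrable outcome $Y$. Write $\pi=p[A]$, let $\mu_0,\mu_1$ be the outcome means in the two arms, and put $v=(p[Y],p[AY])^\top$. Consider an intervention that treats with probability $\Gamma(\pi)$. Under consistency and exchangeability, its mean outcome is $\psi_P$ with
$$F_\Gamma(p)=\Gamma(\pi)\mu_1+\{1-\Gamma(\pi)\}\mu_0=p[Y]+k(\pi)\operatorname{Cov}_p(A,Y)=w(\pi)^\top v, \tag{3}$$
where
$$k(\pi)=\frac{\Gamma(\pi)-\pi}{\pi(1-\pi)},\qquad w(\pi)=\big(1-\pi k(\pi),\;k(\pi)\big)^\top.$$
Marking working values with a tilde, the remainder is
$$R(p,\tilde p)=\{w(\pi)-w(\tilde\pi)\}^\top v-(\pi-\tilde\pi)\,w'(\tilde\pi)^\top\tilde v. \tag{4}$$

*Example One* (Incremental propensity score intervention). The IPSI of Kennedy (2019) has $\Gamma(\pi)=\delta\pi/(\delta\pi+1-\pi)$, with $\delta>0$.

*Example Two* (Power tilt intervention). The PTI of Schmidt and Wikle (2026) has $\Gamma(\pi)=\pi^\delta/\{\pi^\delta+(1-\pi)^\delta\}$, with $\delta>0$.

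### 2.3 Double Robustness: Definitions

A pair of nuisances consists of two maps $a$ and $b$ on $\mathcal C$. The corresponding nuisance functions are $a\{p(x)\}$ and $b\{p(x)\}$. The pair is *variation independent* if the range of $(a,b)$ is the product of the two ranges. This ensures that two separately specified working models cannot contradict each other. We call the sets
$$\mathcal A_s=\{p:a(p)=s\},\qquad \mathcal B_t=\{p:b(p)=t\}$$
the *leaves* of the pair.

To make the impossibility results strong, we ask very little of an estimator. Let $X$ be uniform on $[0,1]$. For working values $(s,t)$ and a finite set $\mathcal S\subset\mathcal C$, let $\mathcal M(s,t;\mathcal S)$ contain the laws for which $p(x)\in\mathcal S\cap\mathcal A_s$ for all $x$, or $p(x)\in\mathcal S\cap\mathcal B_t$ for all $x$.

**Definition 2.1.** $F$ is *doubly robust* for a variation independent pair $(a,b)$ if $\psi_P$ has a uniformly consistent estimator on every model $\mathcal M(s,t;\mathcal S)$.

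The analyst is thus told that one of two given nuisance functions is exactly right, but not which one. Uniformity prevents the analyst from simply learning $p(\cdot)$ at an arbitrarily slow rate, as in Robins and Ritov (1997).

A *doubly robust score* is a family of statistics $\phi_{s,t}(O)$ such that $p[\phi_{s,t}]=F(p)$ for all $p\in\mathcal A_s\cup\mathcal B_t$. Its sample mean satisfies Definition 2.1. Such a score also works for any law of $X$, and for working values that vary with $x$. Our positive results in Sections 3 and 4 all provide one.

## 3 A Characterization of Double Robustness

### 3.1 A Fixed Pair of Nuisances

Our starting point needs no regularity.

**Lemma 3.1.** *Let $p,q\in\mathcal A_s$, let $\lambda\in[0,1]$, and suppose that $\bar p=(1-\lambda)p+\lambda q\in\mathcal C$. Put*
$$\Delta=|F(\bar p)-(1-\lambda)F(p)-\lambda F(q)|.$$
*For every $n$ and every estimator $\hat\psi$,*
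$$\sup_{P\in\mathcal M(s,\,b(\bar p);\,\{p,q,\bar p\})}P^n\big(|\hat\psi-\psi_P|\ge\Delta/3\big)\ge\tfrac12 .$$
*The same holds with the roles of $a$ and $b$ exchanged.*

The proof alternates at random between $p$ and $q$ on a fine partition of the covariate space. This device is familiar from Robins and Ritov (1997) and from the structure-agnostic bounds of Balakrishnan et al. (2023) and Jin and Syrgkanis (2024). The rest of this section uses the following assumption.

**Assumption 1.**

(a) $\mathcal C$ is an open subset of a finite-dimensional affine space of measures of total mass one.

(b) $F$ is smooth. Nuisances are smooth vector-valued maps, and $(a,b)$ has a surjective derivative.

Part (a) covers discrete $O$, and finite mixture submodels for general $O$. By the rank theorem, a pair satisfying (b) is variation independent on suitable small neighborhoods of every point.

**Proposition 3.2.** *Under Assumption 1, the following are equivalent for a variation independent pair.*

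*(a) $F$ is doubly robust for $(a,b)$.*

*(b) $F\{(1-\lambda)p+\lambda q\}=(1-\lambda)F(p)+\lambda F(q)$ whenever $p$ and $q$ share a leaf and their mixture lies in $\mathcal C$.*

*(c) $R(p,q)=0$ whenever $p$ and $q$ share a leaf.*

*(d) $|R(p,q)|\lesssim\|a(p)-a(q)\|\,\|b(p)-b(q)\|$ on each compact subset of $\mathcal C$.*

So if any estimator is doubly robust, then the one-step estimator is, and its remainder is a product of errors.

### 3.2 Main Result

We now let the pair vary. We say that a statement holds *locally* if it holds on some nonempty open subset of $\mathcal C$.

**Theorem 3.3.** *Under Assumption 1, the following are equivalent.*

*(a) Locally, $F$ is doubly robust for some pair.*

*(b) Locally, the graph of $F$ is doubly ruled. That is, some variation independent pair has leaves that are open pieces of affine subspaces, and $F$ is affine on each leaf.*

*(c) Locally, there are a variation independent pair $(a,b)$, a finite matrix $S$ of bounded statistics, a constant matrix $D$ of the same shape, and smooth vectors $\alpha(s),\beta(t)$, such that $\alpha(s)^\top D\beta(t)\ne0$ for all $(s,t)$ and*
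$$\alpha\{a(p)\}^\top\big(p[S]-F(p)D\big)=0,\qquad \big(p[S]-F(p)D\big)\beta\{b(p)\}=0. \tag{5}$$

*In case (c), a doubly robust score is*
$$\phi_{s,t}=\frac{\alpha(s)^\top S\,\beta(t)}{\alpha(s)^\top D\,\beta(t)}. \tag{6}$$
*Moreover, if $F$ is doubly robust on $\mathcal C$ for some pair, then $F$ is algebraic: a nonzero polynomial $H$ satisfies $H\{p,F(p)\}=0$ on $\mathcal C$.*

Expression (6) is the two-sided Rayleigh quotient of numerical linear algebra. It returns the eigenvalue exactly if either eigenvector is correct. The theorem says that, under Assumption 1, this is the only source of double robustness.

The last assertion gives a quick test. The conditional log odds ratio, the log risk ratio and the mutual information of two binary variables are not algebraic. Their covariate averages are therefore not doubly robust for any smooth pair. The assertion also applies without covariates, to any smooth parameter on a finite sample space that has a doubly robust score.

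To see where algebraicity comes from, consider the linear spans of the graph over the leaves. Any two spans from opposite families lie in a common hyperplane, and this is a polynomial condition. We enlarge both families to algebraic sets that satisfy the same condition. A tangent space calculation shows that their intersections still fill only a set of measure zero, and this set contains the graph.

### 3.3 Explicit Forms

In the two cases that cover most applications, the representation can be made explicit.

**Theorem 3.4.** *Suppose that Assumption 1 holds.*

*(a) (One nuisance is a regression.) Let $u=p[W_1]$ and $v=p[W_2]$ be affine coordinates on $\mathcal C$, and let $a(p)=u$. Some $b$ makes $F$ locally doubly robust if and only if, locally,*
$$F=c(u)+C(u)^\top G(u)^{-1}\{v-B(u)\}, \tag{7}$$
*where the scalar $c$, the vectors $B,C$ and the square matrix $G$ are affine in $u$.*

*(b) (Both nuisances are scalar.) Suppose that $F$ is doubly robust for real-valued $a$ and $b$. Near any point where the Hessian of $F$ is nonzero, (5) holds with $2\times2$ matrices. After relabeling each nuisance, one of two cases occurs:*

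*(i) $\phi_{s,t}=S_{00}+sS_{10}+tS_{01}+stS_{11}$;*

*(ii) $D$ is the identity, and $F(p)$ is an ordinary eigenvalue of $p[S]$.*

In part (a), put $b=G^{-1}(v-B)$ and $\alpha=G^{-\top}C$. The score
$$c(W_1)+C(W_1)^\top\tilde b+\tilde\alpha^\top\{W_2-B(W_1)-G(W_1)\tilde b\} \tag{8}$$
has bias $(\tilde\alpha-\alpha)^\top G(u)(b-\tilde b)$. This is a vector form of mixed bias. The product form that Rotnitzky et al. (2021) take as their hypothesis is therefore forced whenever one nuisance is a regression, such as a propensity score.

Case (i) of part (b) is the class of Robins et al. (2008). Case (ii) is, to our knowledge, new as a family of doubly robust estimands. For example, let $S_{ij}$ count the cases of type $i$ generated by a case of type $j$. The largest eigenvalue of $E(S\mid X)$ is a two-type reproduction number, and its average is doubly robust by (6). Since this eigenvalue is not a rational function of the conditional means, it is not of the form (7).

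### 3.4 Approximate Double Robustness

When exact double robustness fails, one might hope for a bias of arbitrarily high order in the error of the incorrect nuisance. The next result rules this out.

**Theorem 3.5.** *Suppose that Assumption 1 holds and that $F$ is a smooth function of $d$ moments of $p$. Fix a pair $(a,b)$ for which $F$ is not locally doubly robust. Then there is $c>0$ with the following property. For every small $\rho$, there is a model $\mathcal M(s,t;\mathcal S)$ in which both working nuisances are uniformly within $\rho$ of the truth, and on which*
$$\inf_{\hat\psi}\sup_P P^n\big(|\hat\psi-\psi_P|\ge c\rho^{d+1}\big)\ge\tfrac12\quad\text{for every }n.$$

This is in the spirit of the classical fact that lines with high enough contact must lie in a variety (Landsberg, 1999). Stochastic intervention effects have $d=3$, and Theorem 4.3 shows that the exponent 4 is attained.

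## 4 Doubly Robust Stochastic Interventions

### 4.1 Classification

The next theorem does not use Assumption 1. The nuisances may be discontinuous or infinite-dimensional, and neither has to be the propensity score. Let $\mathcal C_0$ be the class of all laws of $(A,Y)$ with $0<\pi<1$ and $p[|Y|]<\infty$.

**Theorem 4.1.** *Let $\Gamma:(0,1)\to[0,1]$ be real analytic. The following are equivalent.*

*(a) $F_\Gamma$ is doubly robust for some pair, on some class $\mathcal C\subseteq\mathcal C_0$ that contains two laws with different propensity scores, each with $\mu_1\ne\mu_0$.*

*(b) $\Gamma$ has the form (2), with $Q(\pi)=q_0+q_1\pi+q_2\pi^2$ free of zeros in $(0,1)$.*

*In that case $F_\Gamma$ is doubly robust on all of $\mathcal C_0$ for the pair $(\pi,b)$, where*
$$v=\Psi(\pi)b,\qquad \Psi(\pi)=\begin{pmatrix}-q_1-q_2\pi&1\\ q_0&\pi\end{pmatrix}, \tag{9}$$
*and*
$$R(p,\tilde p)=\{w(\pi)-w(\tilde\pi)\}^\top\Psi(\pi)(b-\tilde b). \tag{10}$$

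Because $\Psi$ is affine, the second nuisance solves
$$E\{(Y,AY)^\top-\Psi(A)\,b(X)\mid X\}=0.$$
It can therefore be fitted without a propensity model. Constant and affine $\Gamma$, which are doubly robust with the usual nuisances, correspond to $Q=\pi(1-\pi)$.

**Corollary 4.2.** *The IPSI effect is doubly robust for every $\delta>0$. The PTI effect is doubly robust if and only if $\delta\in\{1,2,3\}$.*

*Proof.* For the IPSI, take $N=\delta-1$ and $Q=1+(\delta-1)\pi$. For the PTI, take $N=0$ when $\delta=1$. When $\delta\in\{2,3\}$, take $N=2\pi-1$ and $Q=\pi^\delta+(1-\pi)^\delta$, which is quadratic in both cases. Conversely, (2) is a rational map of degree at most three, and passing to odds preserves degree. On the odds scale the PTI is $o\mapsto o^\delta$. ∎

For the IPSI, the score involves only the second coordinate of $b$. This coordinate is the conditional intervention mean,
$$b_2(X)=\frac{E(\delta^AY\mid X)}{E(\delta^A\mid X)},$$
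which is a regression of $Y$ on $X$ with known weights $\delta^A$. The score and its conditional bias are
$$\tilde b_2+\frac{\delta^A(Y-\tilde b_2)}{1+(\delta-1)\tilde\pi},\qquad \frac{(\delta-1)(\pi-\tilde\pi)(b_2-\tilde b_2)}{1+(\delta-1)\tilde\pi}.$$
The score itself is not new. Kallus and Uehara (2024) write the influence function in this form, although their analysis retains the squared propensity error. The algebra is that of the exponentially tilted missing data functional in Robins et al. (2008), and related ratio forms are used for continuous exposures (Schindl et al., 2026). The contribution of Theorem 4.1 is the complete list.

### 4.2 All Other Interventions

For interventions outside (2), a change of the second nuisance still removes the squared term.

**Theorem 4.3.** *Let $\Gamma$ be real analytic and not of the form (2). Then $\det(w',w'')$ has only isolated zeros. On any compact interval $J\subset(0,1)$ that avoids them, let $\Psi$ be a fundamental matrix of the linear system*
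$$2\,w'^\top v'+w''^\top v=0,\qquad 3\,w''^\top v'+w'''^\top v=0, \tag{11}$$
*and define $b$ by $v=\Psi(\pi)b$. For $\pi,\tilde\pi\in J$ and bounded $\tilde b$,*
$$|R(p,\tilde p)|\lesssim|\pi-\tilde\pi|\,\|b-\tilde b\|+|\pi-\tilde\pi|^4. \tag{12}$$
*The exponent 4 is optimal. The lower bound of Theorem 3.5 holds with $d=3$ for every pair satisfying Assumption 1, on any class where $(\pi,v)$ ranges over an open set.*

### 4.3 BvM Result

Now let $Z=(X_1,A_1,\dots,X_T,A_T,Y)$, and let $H_j$ be the history preceding $A_j$. The intervention replaces $\pi_j=P_0(A_j=1\mid H_j)$ by $\Gamma_j(\pi_j)$. Let $k_j$ and $w_j$ be as in (3). Take $\Psi_j$ from (9) if $\Gamma_j$ has the form (2), and from (11) otherwise. Starting from $\bar m_{T+1}=Y$, define
$$v_j=E\{(1,A_j)^\top\bar m_{j+1}\mid H_j\},\qquad \bar m_j=w_j(\pi_j)^\top v_j,\qquad b_j=\Psi_j(\pi_j)^{-1}v_j .$$
The g-formula gives $\psi=E\,\bar m_1$. For working nuisances, set $\tilde G_{T+1}=Y$ and
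$$\tilde G_j=\tilde G_{j+1}+(A_j-\tilde\pi_j)\big\{k_j(\tilde\pi_j)\tilde G_{j+1}+w_j'(\tilde\pi_j)^\top\Psi_j(\tilde\pi_j)\tilde b_j\big\}.$$
At the true nuisances, this recursion gives the uncentered efficient influence function $G_1$ (Kennedy, 2019; Schmidt and Wikle, 2026).

We use a cross-fitted version of the one-step posterior of Yiu et al. (2025). Split the sample into halves. For each half, draw nuisances from a posterior computed on the other half, and evaluate $\tilde G_1$. One draw $\psi_{\text{1-step}}$ is the average of all $n$ values, with independent $\mathrm{Dirichlet}(1,\dots,1)$ weights.

**Assumption 2.** The following hold for each $j$.

(a) *Bounds.* $Y$ and the draws $\tilde b_j$ are uniformly bounded. Both $\pi_j$ and its draws take values in a compact interval $J_j$ on which $w_j$ and $\Psi_j$ are smooth and $\Psi_j$ is invertible. If $\Gamma_j$ is not of the form (2), then $J_j$ is as in Theorem 4.3.

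(b) *Product rate.* Both posteriors contract in $L_2(P_0)$ at rates $\rho_{j,n}\to0$ for $\pi_j$ and $\varepsilon_{j,n}\to0$ for $b_j$, and $\sqrt n\,\rho_{j,n}\varepsilon_{j,n}\to0$.

(c) *Propensity rate.* If $\Gamma_j$ is not of the form (2), the posteriors for $\pi_j$ also contract in $L_4(P_0)$ at a rate $o(n^{-1/8})$.

**Theorem 4.4.** *Under Assumption 2, the conditional law of $\sqrt n(\psi_{\text{1-step}}-\mathbb P_nG_1)$ given the data converges to $N(0,\operatorname{Var}G_1)$ in bounded Lipschitz distance, in probability. Here $\mathbb P_n$ is the empirical measure.*

For the IPSI, and for the PTI with $\delta\in\{2,3\}$, we may take $J_j=[0,1]$. These effects then need neither strong positivity nor any separate rate for the propensity score. For the IPSI, the rate $\varepsilon_{j,n}$ is needed only for $\bar m_j$.

The rate conditions are weaker than (1). Under Assumption 2(a), $b_j$ is a Lipschitz function of the propensity score and the two arm-specific regressions, so (1) implies parts (b) and (c). The converse fails. For instance, the IPSI permits $\rho_{j,n}=n^{-1/10}$ when $\varepsilon_{j,n}=o(n^{-2/5})$.

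## 5 An Application to Partially Linear Models

Let $h$ be a real analytic inverse link on an open interval, with $h'\neq0$. For binary $A$, consider the model
$$E(Y\mid A,X)=h\{\theta A+\eta(X)\}.$$
Here $F(p)=h^{-1}(\mu_1)-h^{-1}(\mu_0)$ is assumed to equal $\theta$ at every $x$. We adapt Definition 2.1 in two ways. The models $\mathcal M(s,t;\mathcal S)$ are restricted to laws with $F\{p(x)\}$ constant, and the triple $(F,a,b)$ must be variation independent. We call the link *doubly robust* if the adapted definition holds for some pair, on some class where $(\mu_0,\mu_1)$ ranges over a nonempty open set.

**Theorem 5.1.** *The link is doubly robust if and only if $h(u)$ is a fractional linear transformation of $u$, of $e^{cu}$, or of $\tan(cu)$, for some $c\neq0$.*

The identity, log and logit links are on this list, and so is the reciprocal link. Equivalently, the condition says that the Schwarzian derivative
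$$(h''/h')'-\tfrac12(h''/h')^2$$
is constant. For the probit link it equals $-1-u^2/2$, and for the complementary log-log link it equals $-(1+e^{2u})/2$. No change of nuisance functions can do for these links what Chen (2007) did for the logit.

## 6 Discussion

Double robustness in some parameterization is a property of the estimand, and it can be read from the straight lines in its graph. Dependence of an intervention on the propensity score is not itself an obstacle. What matters is whether that dependence has the form (2).

The results have limits. The structure theorems are local and assume a finite-dimensional family of conditional laws, although Lemma 3.1 and Theorems 4.1 and 5.1 do not need a finite dimension. Nuisances are computed from the conditional law at each covariate value; Section S.5 relaxes this for stochastic interventions. Variation independence cannot simply be dropped, since every estimand would otherwise qualify with $a(p)=b(p)=p$.

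In practice, the gain depends on whether the new nuisance is easy to model. For the IPSI it is the conditional mean under the intervention, which changes with $\delta$. A simple model for it is a different assumption from a simple model for $\mu_0$ and $\mu_1$. Our BvM theorem also uses sample splitting, and we have not studied finite-sample performance. A classification of multiply robust functionals with three or more nuisances is a natural next problem.

## Supplementary Material

### S.1 A Fixed Pair of Nuisances

**Proof of Lemma 3.1.** We may assume $\Delta>0$. Divide $[0,1]$ into $m$ equal cells. Independently in each cell, set $p(x)=q$ with probability $\lambda$ and $p(x)=p$ otherwise. Every resulting law is in the stated model, and so is the law $\bar P$ with $p(x)\equiv\bar p$.

If the $X_i$ fall in distinct cells, then under this random construction the $O_i$ are conditionally independent with law $\bar p$. The mixture law of the sample is therefore within $n^2/m$ of $\bar P^n$ in total variation. As $m\to\infty$, the random estimand converges in probability to $(1-\lambda)F(p)+\lambda F(q)$.

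Let $E=\{|\hat\psi-F(\bar p)|<\Delta/3\}$. The error probability under $\bar P$ is $1-\bar P^n(E)$. The average error probability under the mixture is at least $\bar P^n(E)-o(1)$ as $m\to\infty$. Hence the supremum is at least $1/2$. ∎

**Proof of Proposition 3.2.** Lemma 3.1 gives (a)⇒(b). Differentiating (b) at $\lambda=0$ gives $DF(p)(q-p)=F(q)-F(p)$, which is (c).

Assume (c). Given $(s,t)$, choose $q\in\mathcal A_s\cap\mathcal B_t$. Bounded statistics separate measures, so every affine function on the finite-dimensional class $\mathcal C$ is the mean of a bounded statistic. A statistic with mean $\ell_q$ is a doubly robust score, which proves (a).

Clearly (d) implies (c). For the converse, note that surjectivity of $D(a,b)$ implies that $\ker Da+\ker Db$ is the whole tangent space. An affine function is therefore determined by its values on $\mathcal A_s\cup\mathcal B_t$. By (c), $\ell_q$ depends on $q$ only through $(s,t)=(a,b)(q)$, and we write it as $\ell_{s,t}$. It is smooth in $(s,t)$ because $(a,b)$ has smooth local right inverses. With $(s_0,t_0)=(a,b)(p)$,
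$$R(p,q)=(\ell_{s_0,t}+\ell_{s,t_0}-\ell_{s_0,t_0}-\ell_{s,t})(p).$$
This is a mixed second difference of a smooth function on a product of open sets. On compact sets it is $O(\|s-s_0\|\,\|t-t_0\|)$. ∎

We record one consequence. For fixed $s$, the functions $\ell_{s,t}$ agree on $\mathcal A_s$, and hence on its affine hull. Every $p\in\mathcal C$ satisfies $F(p)=\ell_{s,b(p)}(p)$. By this and the symmetric argument,
$$F\text{ is affine on the intersection of }\mathcal C\text{ with the affine hull of any leaf.} \tag{S1}$$

### S.2 Proof of Theorem 3.3

Let $\mathbb V=\operatorname{span}(\mathcal C)\oplus\mathbb R$ and $\gamma(p)=(p,F(p))$. For a doubly robust pair, put
$$L_s=\operatorname{span}\gamma(\mathcal A_s),\qquad K_t=\operatorname{span}\gamma(\mathcal B_t).$$
Extend $\ell_{s,t}$ linearly to $\operatorname{span}(\mathcal C)$, and define the linear form $U_{s,t}(m,y)=\ell_{s,t}(m)-y$. It vanishes on $L_s+K_t$. For $p\in\mathcal A_s\cap\mathcal B_t$, this sum contains $\gamma(p)$ and every tangent vector to the graph at $p$. Hence
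$$L_s+K_t=\ker U_{s,t}\quad\text{for all }(s,t). \tag{S2}$$

**(a)⇒(b).** Choose $s_0$ so that the affine hull of $\mathcal A_{s_0}$ has maximal dimension $r$. Pick affinely independent points $p_0,\dots,p_r\in\mathcal A_{s_0}$. Since $Da$ is surjective, they extend to smooth maps $p_i(s)\in\mathcal A_s$. By maximality, these points generate the affine hull of $\mathcal A_s$ for $s$ near $s_0$.

Let $\Sigma$ be an affine subspace through $p_0$ that is complementary to the hull of $\mathcal A_{s_0}$. The map
$$(\sigma,\lambda)\mapsto\sigma+\sum_{i=1}^r\lambda_i\big[p_i\{a(\sigma)\}-p_0\{a(\sigma)\}\big],\qquad(\sigma,\lambda)\in\Sigma\times\mathbb R^r,$$
has an invertible derivative at $(p_0,0)$. Take its coordinate $\sigma$ as a new nuisance $a^*$. The leaves of $a^*$ are open pieces of the affine hulls of the old leaves, so $F$ is affine on them by (S1).

At $p_0$ we have $\ker Da^*\supseteq\ker Da$, so $(a^*,b)$ has a surjective derivative. On a suitable neighborhood it is variation independent and satisfies Proposition 3.2(b). Repeating the construction for $b$ proves (b).

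**(b)⇒(c).** The pair in (b) is doubly robust by Proposition 3.2, so (S2) holds. Its subspaces $L_s$ and $K_t$ have smooth local bases. Let $\alpha(s)$ be the exterior product of such a basis of $L_s$. At one point $(s_0,t_0)$, select members of the basis of $K_t$ that complete the basis of $L_s$ to a basis of $L_s+K_t$. Let $\beta(t)$ be their exterior product, or 1 if none is needed.

On a small product neighborhood of $(s_0,t_0)$, the linear form
$$z\mapsto z\wedge\alpha(s)\wedge\beta(t)$$
is nonzero and has kernel $L_s+K_t$. Here we identify the top exterior power of $\mathbb V$ with $\mathbb R$.

For fixed $z$, this expression is a bilinear form on $\operatorname{span}\{\alpha(s)\}\times\operatorname{span}\{\beta(t)\}$. Fix bases of these two spaces, and let $M(z)$ be its matrix. Since $M$ is linear in $z$, we can write $M(p,y)=p[S]-yD$ with $S$ bounded.

Since $\gamma(p)\in L_{a(p)}$, we have $\alpha\{a(p)\}^\top M\{\gamma(p)\}\beta(t)=0$ for all $t$. The vectors $\beta(t)$ span their space, so the first equation in (5) follows. The second follows in the same way from $\gamma(p)\in K_{b(p)}$. Finally, $(0,1)\notin\ker U_{s,t}$, so $\alpha(s)^\top D\beta(t)\ne0$.

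**(c)⇒(a).** By (5), the statistic (6) has mean $F(p)$ if $s=a(p)$ or $t=b(p)$.

**Algebraicity.** We use three standard facts (Bochnak et al., 1998, Chapter 2):

- A real algebraic set is a finite union of connected smooth semialgebraic manifolds.
- A projection of a semialgebraic set is semialgebraic.
- A semialgebraic set with empty interior lies in the zero set of a nonzero polynomial.

Identify each subspace $L\subseteq\mathbb V$ with its orthogonal projection $P_L$. Then $L+K\ne\mathbb V$ is the polynomial condition $\det(P_L+P_K)=0$. Define
$$\mathscr K=\{K:L_s+K\ne\mathbb V\text{ for all }s\},\qquad \mathscr L=\{L:L+K\ne\mathbb V\text{ for all }K\in\mathscr K\}.$$
Both sets are algebraic, being intersections of algebraic sets. They contain all $K_t$ and all $L_s$ respectively, by (S2) and by construction.

Decompose both sets into connected smooth semialgebraic manifolds, and fix one piece of each. On the product of these pieces, $\dim L$ and $\dim K$ are constant, and $L+K$ is never all of $\mathbb V$. Since rank is lower semicontinuous, the subset where $L+K$ is a hyperplane is open. Over that subset $L\cap K$ has constant dimension, so
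$$I=\{(L,K,z):L+K\text{ is a hyperplane},\ z\in L\cap K\}$$
is a smooth semialgebraic vector bundle.

The base of this bundle is open in a product. Every tangent vector to $I$ is therefore the sum of one along which $L$ is fixed and one along which $K$ is fixed. The $z$-component of the first lies in $L$, and that of the second lies in $K$. Thus the derivative of $(L,K,z)\mapsto z$ has image in $L+K$ and is nowhere surjective. By Sard's theorem, the image of $I$ has measure zero.

The union of these images over the finitely many pairs of pieces is semialgebraic and has measure zero. Some nonzero polynomial therefore vanishes on it. The union is a cone, so we may replace the polynomial by one of its nonzero homogeneous components. By (S2), the union contains every $\gamma(p)$. A nonzero homogeneous polynomial remains nonzero on the affine hyperplane of total mass one, and this restriction is the required $H$. ∎

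### S.3 Proof of Theorem 3.4

**Part (a).** If (7) holds, then $(u,b)$ is a local coordinate system and (8) is a doubly robust score.

For the converse, work in a product of small balls around a point $(u_0,v_0)$. By (S1), $F$ is affine in $v$ for each $u$, and we extend it affinely to all $v$. Let $\mathscr E$ be the set of pairs of affine maps $(B,c)$ such that
$$F\{u,B(u)\}=c(u)\quad\text{for all }u\text{ near }u_0.$$
Since $F$ is affine in $v$, the set $\mathscr E$ is closed under affine combinations.

For $v$ near $v_0$, the tangent space of the $b$-leaf through $(u_0,v)$ projects onto the $u$-coordinates. The affine hull of that leaf therefore contains the graph of an affine map $B$ with $B(u_0)=v$. By (S1), this $B$ belongs to a pair in $\mathscr E$. Hence $(B,c)\mapsto B(u_0)$ maps $\mathscr E$ onto the whole $v$-space.

Choose $(B,c)\in\mathscr E$ and directions $(G_i,C_i)$ of $\mathscr E$ such that the vectors $G_i(u_0)$ form a basis. Let $G$ have columns $G_i$, and let $C$ have entries $C_i$. For $u$ near $u_0$ and every vector $b$,
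$$F\{u,B(u)+G(u)b\}=c(u)+C(u)^\top b.$$
This is (7).

**Part (b).** We show that the forms $U_{s,t}$ trace a doubly ruled surface, and then use the classical argument with three skew lines (Hilbert and Cohn-Vossen, 1952).

The affine function $\partial_t\ell_{s,t}$ vanishes on $\mathcal A_s$. At $p\in\mathcal A_s\cap\mathcal B_t$, its linear part is therefore $\kappa\,Da$ for some scalar $\kappa$. Likewise, the linear part of $\partial_s\ell_{s,t}$ is $\kappa'Db$. Differentiating the identity $DF(p)=D\ell_{a(p),b(p)}$ gives
$$D^2F=\kappa'\,Da\otimes Db+\kappa\,Db\otimes Da.$$
The Hessian is symmetric and nonzero, so $\kappa=\kappa'\ne0$. It follows that $U,\partial_sU,\partial_tU$ are linearly independent. All three vanish at $\gamma(p)$. Restrict $(s,t)$ to a rectangle on which this holds and $U$ is injective. Distinct values of $U$ are not proportional, since all have last coordinate $-1$.

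The spaces $L_s$ and $K_t$ have codimension at most two. Their annihilators therefore have dimension exactly two, and equal
$$\mathcal R_s=\operatorname{span}\{U_{s,t}:t\},\qquad \mathcal T_t=\operatorname{span}\{U_{s,t}:s\}.$$
Let $\mathbb E$ be the span of all $U_{s,t}$. For $s\ne s'$, each $\mathcal T_t$ is spanned by $U_{s,t}$ and $U_{s',t}$. Hence $\mathbb E=\mathcal R_s+\mathcal R_{s'}$ has dimension three or four. If the dimension were three, then $U,\partial_sU,\partial_tU$ would span $\mathbb E$ at every point, and $\mathbb E$ would annihilate every nearby $\gamma(p)$. This is impossible, because those vectors span at least a hyperplane. So $\dim\mathbb E=4$, and the planes $\mathcal R_s$ are pairwise complementary.

Fix distinct $s_0,s_1,s_2$. Identify $\mathbb E$ with $\mathbb R^2\oplus\mathbb R^2$ so that $\mathcal R_{s_0}$ and $\mathcal R_{s_1}$ are the summands and $\mathcal R_{s_2}$ is the diagonal. Write $U_{s_0,t}=(\beta(t),0)$. Since $\mathcal T_t$ meets all three planes nontrivially, it is spanned by $(\beta(t),0)$ and $(0,\beta(t))$.

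For $s\neq s_1$, the plane $\mathcal R_s$ is the graph of a linear map of $\mathbb R^2$. It meets every $\mathcal T_t$ nontrivially, so every $\beta(t)$ is an eigenvector of that map. These vectors have infinitely many directions, so the map is scalar. Viewing $\mathbb E$ as $\mathbb R^2\otimes\mathbb R^2$, we conclude that $U_{s,t}$ is proportional to $\alpha(s)\otimes\beta(t)$ for some smooth $\alpha$.

Evaluating the four basis forms of $\mathbb E$ at $(p,y)$ gives a $2\times2$ matrix $p[S]-yD$ that satisfies (5), with $\alpha^\top D\beta\ne0$. If $D$ has rank one, change bases so that $D=\operatorname{diag}(1,0)$. Scale $\alpha$ and $\beta$ to have first entry one, and use their second entries as the nuisance values. Then (6) is case (i). If $D$ has rank two, change bases so that $D$ is the identity, which is case (ii). ∎

### S.4 Proof of Theorem 3.5

Write $F(p)=f(p[W])$, where $W$ has $d$ components. In this proof let
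$$\gamma(p)=(1,p[W],F(p))\in\mathbb R^{d+2},$$
and let $U_p$ be the nonzero linear form, built from $f$ and its gradient, for which $U_p\gamma(q)=R(q,p)$.

*Step 1: some derivative of order at most $d+1$ is nonzero.* Suppose to the contrary that, along every smooth curve contained in a leaf,
$$U\gamma^{(i)}=0\quad\text{at all points, for }i=0,\dots,d+1.$$
These $d+2$ derivatives lie in a hyperplane, so they are linearly dependent everywhere. On a dense open subset of the parameter interval, the first index $i$ for which $\gamma^{(i)}$ depends on its predecessors is locally constant. There the dependence has smooth coefficients. Differentiating it shows that all higher derivatives lie in the span of the same predecessors. Thus $U\gamma^{(i)}=0$ for all $i$ on a dense set, and everywhere by continuity.

Take local coordinates that include $a$. Let $\mathcal O(p)$ be the span of $\gamma(p)$ and all its partial derivatives in the remaining coordinates. By the previous paragraph and polarization, $U_p$ vanishes on $\mathcal O(p)$. The dimension of $\mathcal O(p)$ is lower semicontinuous, so it is locally constant on a dense open set.

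On that set, $\mathcal O$ has smooth local bases whose derivatives along the $a$-leaves stay in $\mathcal O$. It is therefore locally constant along these leaves. Hence $\gamma(q)\in\mathcal O(p)$ and $R(q,p)=0$ for nearby $p,q$ in one $a$-leaf. The same argument applies to $b$. At a point in both dense open sets, Proposition 3.2 gives local double robustness, which is a contradiction.

*Step 2: a chord on which $F$ is not affine.* By Step 1, some curve $p_r$ in a leaf satisfies $|R(p_r,p_0)|\gtrsim r^{d+1}$ for small $r>0$. Put
$$g(\lambda)=F\{(1-\lambda)p_0+\lambda p_r\}-(1-\lambda)F(p_0)-\lambda F(p_r).$$
Then $g'(0)=-R(p_r,p_0)$. On $[0,1]$, the function $g$ is within $O(r^{d+2})$ of its Taylor polynomial of degree $d+1$. Equivalence of norms on polynomials of that degree gives
$$|g'(0)|\lesssim\max_{[0,1]}|g|+r^{d+2}.$$
Thus $\max|g|\gtrsim r^{d+1}$. Apply Lemma 3.1 at a maximizing $\lambda$, with $r$ a small multiple of $\rho$. The three laws involved have nuisance values within $O(r)$ of each other. ∎

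### S.5 Stochastic Intervention Proofs

**Proof of Theorem 4.1.** Assume (a), and let $p,q$ be the two given laws. By variation independence, some $p^*$ has $a(p^*)=a(p)$ and $b(p^*)=b(q)$. Its propensity score differs from that of $p$ or from that of $q$; say it differs from that of $p$. By Lemma 3.1, $F_\Gamma$ is affine on an initial part of the segment from $p$ to $p^*$.

Parameterize this part by $\pi$. The means of $Y$ and $AY$ are affine in $\pi$, so the covariance of $A$ and $Y$ is a polynomial $Q(\pi)$ of degree at most two. It is nonzero at $p$. By (3), $k(\pi)Q(\pi)$ equals an affine function $N(\pi)$ on an interval, and analyticity extends this identity to $(0,1)$. If $k\equiv0$, take $N=0$ and $Q=1$. Otherwise, each zero of $Q$ in $(0,1)$ is a zero of $N$ of at least the same order, and can be cancelled. This proves (b).

Now assume (b). Since $\det\Psi=-Q$, the pair $(\pi,b)$ has range $(0,1)\times\mathbb R^2$. For any smooth invertible $\Psi$, equation (4) can be written as
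$$R(p,\tilde p)=\{w(\pi)-w(\tilde\pi)\}^\top\Psi(\pi)(b-\tilde b)+e(\pi)-e'(\tilde\pi)(\pi-\tilde\pi), \tag{S3}$$
where
$$e(\pi)=\{w(\pi)-w(\tilde\pi)\}^\top\Psi(\pi)\tilde b.$$
For the matrix in (9), both $\Psi$ and $w^\top\Psi=(N-q_1-q_2\pi,\ 1)$ are affine in $\pi$. Hence $e$ is affine with $e(\tilde\pi)=0$, and (10) follows. The statistic
$$w(\tilde\pi)^\top(Y,AY)^\top+(A-\tilde\pi)\,w'(\tilde\pi)^\top\Psi(\tilde\pi)\tilde b$$
has mean $F_\Gamma(p)-R(p,\tilde p)$, so it is a doubly robust score. ∎

*Second nuisances that pool covariate values.* Let $b(P)$ be any function of the joint law that is variation independent of the covariate law and the propensity function. Suppose that for each $(\tilde\pi,\tilde b)$, some statistic has mean $\psi_P$ whenever either value is correct. Then (2) is still necessary.

To see this, take two joint laws with the same $b$, the same covariate law and different constant propensities, the first having $\operatorname{Cov}(A,Y)\ne0$. Any mixture of them has a constant propensity $\tilde\pi$. The statistic for $(\tilde\pi,b)$ is unbiased under all three laws, so $\psi$ is affine along the mixtures. When the propensity is constant, $\psi$ equals $F_\Gamma$ at the marginal law of $(A,Y)$. The argument above now applies.

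**Proof of Theorem 4.3.** Suppose that $\det(w',w'')\equiv0$. Then on some interval $w'$ either vanishes or has constant direction, so $w^\top v$ is constant there for a fixed vector $v\neq0$. This says that $k(\pi)(v_2-\pi v_1)$ is constant, which gives (2). Hence the analytic function $\det(w',w'')$ is not identically zero, and its zeros are isolated.

On $J$, the system (11) can be solved for $v'$, so it has a smooth invertible fundamental matrix. Put $v(\pi)=\Psi(\pi)\tilde b$. Differentiating the first equation in (11) and subtracting the second gives $w'^\top v''=0$. At $\tilde\pi$, the function $e$ in (S3) therefore satisfies
$$e''=2w'^\top v'+w''^\top v=0,\qquad e'''=3w'^\top v''+3w''^\top v'+w'''^\top v=0.$$
Taylor's theorem in (S3) proves (12).

By Theorem 4.1, no pair is locally doubly robust on the stated classes. Since $F_\Gamma$ depends on three moments, Theorem 3.5 applies with $d=3$. ∎

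**Proof of Theorem 4.4.** Put $\tilde\omega_j=1+k_j(\tilde\pi_j)(A_j-\tilde\pi_j)$. Let $R_j$ be (4), evaluated at $(\pi_j,v_j)$ and $(\tilde\pi_j,\Psi_j(\tilde\pi_j)\tilde b_j)$. For fixed working nuisances, the recursion gives
$$E(\tilde G_j\mid H_j)-\bar m_j=E\{\tilde\omega_j(\tilde G_{j+1}-\bar m_{j+1})\mid H_j\}-R_j.$$
Iterating over $j$,
$$E\tilde G_1-\psi=-\sum_{j=1}^TE\Big(R_j\prod_{i<j}\tilde\omega_i\Big).$$
The weights are bounded. By (10), (12) and the Cauchy–Schwarz inequality, this sum is $o(n^{-1/2})$, uniformly on the contraction sets of Assumption 2. On the same sets $\|\tilde G_1-G_1\|_{L_2(P_0)}\to0$, because $\tilde G_1$ is Lipschitz in the bounded nuisances.

Write the Dirichlet weights as $\xi_i/\sum_l\xi_l$, with independent standard exponential variables $\xi_i$. Condition on one half of the data and on the posterior draw made from it. Over the other half, the variables $\xi_i(\tilde G_1-G_1)(Z_i)$ are independent. When the draw is in the contraction set, they have mean $o(n^{-1/2})$ and variance $o(1)$, so their sum is $o_P(\sqrt n)$. Applying this to both halves gives
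$$\psi_{\text{1-step}}=\frac{\sum_i\xi_iG_1(Z_i)}{\sum_i\xi_i}+o_P(n^{-1/2})$$
under the joint law of data and draws. By Markov's inequality, the error is also negligible conditionally on the data, in probability. For a fixed bounded function, the Bayesian bootstrap mean, centered at the sample mean and scaled by $\sqrt n$, is conditionally asymptotically normal with that function's variance (Lo, 1987). This completes the proof. ∎

### S.6 Proof of Theorem 5.1

*Necessity.* Lemma 3.1 remains valid in the restricted model when $F(p)=F(q)$, because every law in its proof then has $F\{p(x)\}$ constant.

For each $\theta$ in an open interval, there are laws $p,q$ with $F=\theta$ and different values of $\mu_0$. Choose $p^*$ with $F(p^*)=\theta$, $a(p^*)=a(p)$ and $b(p^*)=b(q)$. Its value of $\mu_0$ differs from that of at least one of them, say $p$. By the lemma, $F=\theta$ on an initial part of the segment from $p$ to $p^*$.

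Along a segment, both $\mu_0$ and $\mu_1$ are fractional linear functions of the mixing weight, and here $\mu_0$ is not constant. So $h(u+\theta)$ is a fractional linear function of $h(u)$ on an interval of $u$.

Two functions with nonvanishing derivative have the same Schwarzian derivative exactly when one is a fractional linear transformation of the other. By analyticity, the Schwarzian of $h$ is therefore invariant under every shift $\theta$ in an interval, wherever both sides are defined. Hence it is constant. The Schwarzians of $u$, $e^{cu}$ and $\tan(cu)$ are $0$, $-c^2/2$ and $2c^2$. These cover all constants, which gives the list.

*Sufficiency.* For a listed link, the addition formulas give
$$h(u+\theta)=\frac{c_{11}h(u)+c_{12}}{c_{21}h(u)+c_{22}},$$
with an invertible matrix $(c_{ij})$ that is smooth in $\theta$. Let $Y$ take two fixed values that enclose the means under consideration, so that $(\pi,\mu_0,\mu_1)$ are coordinates. Define
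$$a=\frac{\pi}{(1-\pi)(c_{21}\mu_0+c_{22})},\qquad b=\mu_1,$$
with the $c_{ij}$ evaluated at $\theta=F(p)$. Then $(F,a,b)$ is also a local coordinate system.

Consider the estimating function
$$A(Y-t)-s(1-A)\big\{c_{11}Y+c_{12}-t(c_{21}Y+c_{22})\big\}.$$
At the true $\theta$, its mean is $\pi(b-t)(1-s/a)$, which vanishes if either working value is correct. When both are correct, the derivative of its mean in $\theta$ is $-\pi\,h'\{h^{-1}(\mu_1)\}\neq0$. On a small box in $(F,a,b)$, this derivative has constant sign and is bounded away from zero.

The sample average of the estimating function depends on finitely many bounded moments. It therefore converges uniformly in $\theta$ and over the model. A minimizer of its absolute value over the closure of the range of $\theta$ is uniformly consistent. ∎
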